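\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}
\newcommand\C{\mathbb C}\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\cE{\mathcal E}\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\la[1]{\langle #1\rangle}

\begin{document}
\title[Transport of product measures by the NLS flow]
{Transport of product measures by the flow of the nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
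We study the periodic 1d quintic Schr\"odinger equation with data
$\sum\la n^{-s}X_ne^{inx}$, where the $X_n$ are independent copies of a nonzero random variable with finite moments. For $s>2/3$, the law of the data is quasi-invariant if and only if $X_0$ has a radial, almost everywhere positive density whose square root lies in $H^{1/2}(\R^2)$. For $1/2<s\le 2/3$, the critical Sobolev index is $1/(3s)$. In particular gaussian measures are quasi-invariant for all $s>1/2$. The results are global in time for the defocusing equation and hold up to the blow-up time for the focusing one.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
Planchon, Tzvetkov and Visciglia \cite{PTV} proved that the gaussian measures with covariance $(1-\partial_x^2)^{-s}$, $s=2,4,6,\dots$, are quasi-invariant under the defocusing quintic NLS on the circle. The purpose of this paper is to determine which property of the gaussian law is responsible for this. We allow the Fourier coefficients to have any law with finite moments, and we take any $s>1/2$, which is the whole range where the data have finite mass. The answer is a condition of fractional smoothness on the density, with a sharp exponent for every $s$.

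\subsection{Random Fourier series and the linear equation}
Let $\T=\R/2\pi\Z$, with measure normalized to $1$, and set $a_n=\la n^{-s}=(1+n^2)^{-s/2}$. Throughout, $\theta\ne\delta_0$ is a probability measure on $\C=\R^2$ with finite moments of all orders, and $\nu=\theta^{\otimes\Z}$. We write $\mu_{s,\theta}$ for the image of $\nu$ by
\begin{equation}\label{data}
X=(X_n)_{n\in\Z}\longmapsto\sum_{n\in\Z}a_nX_ne^{inx}.
\end{equation}
It is a measure on $H^{s'}(\T)$ for every $s'<s-1/2$. The linear Schr\"odinger flow multiplies $X_n$ by $e^{-in^2t}$, so it preserves $\mu_{s,\theta}$ exactly when $\theta$ is invariant under rotations. Thus the linear equation does not single out the gaussian law. Data with independent, not necessarily gaussian, coefficients are common in the study of random waves; see for instance \cite{dST}.

\subsection{Quasi-invariance for the defocusing NLS}
We turn to
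\begin{equation}\label{NLS}
(i\partial_t+\partial_x^2)u=|u|^4u,\qquad t\in\R,\ x\in\T.
\end{equation}
By Bourgain \cite{B1}, for every $s'>0$ this equation is locally well-posed in $H^{s'}$, for a time depending on the norm of the datum, with continuous dependence in $C_tH^{s'}\cap L^6_{t,x}$. Xu, Yang and Zhang \cite[Theorem 1.1]{XYZ} recently proved that all these solutions are global; this was known for $s'>2/5$ \cite{LWX} and for $s'>1/3$ \cite{Do}. Let $\Phi(t)$ be the flow. A measure $\mu$ is \emph{quasi-invariant} if $\Phi(t)_\#\mu\ll\mu$ for all $t\in\R$.

The study of this property for dispersive equations was initiated in \cite{Tz}. For \eqref{NLS}, the best result of which we are aware in the literature is the following.

\begin{theorem}[Knezevitch \cite{K2}]\label{known}
If $\theta$ is the standard complex gaussian and $s>9/10$, then $\mu_{s,\theta}$ is quasi-invariant.
\end{theorem}

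The case $s=1$ comes from the invariance of the Gibbs measure \cite{B2}, the even integers are the main theorem of \cite{PTV}, and $s>3/2$ is in \cite{K1}. Bounds on the densities and higher powers are treated in \cite{K3}. We know of no such result for a non-gaussian $\theta$.

For $\alpha>0$, write $\theta\in\cH^\alpha$ if
\[
d\theta=\psi(z)^2\,dz,\quad\text{where $\psi$ is radial, $\psi>0$ a.e., and }\psi\in H^\alpha(\R^2).
\]
Here is the main theorem.

\begin{theorem}\label{main}
\begin{enumerate}
\item Let $s>2/3$. Then $\mu_{s,\theta}$ is quasi-invariant under the flow of \eqref{NLS} if and only if $\theta\in\cH^{1/2}$.
\item Let $1/2<s\le2/3$. If $\theta\in\cH^\alpha$ for some $\alpha>\frac1{3s}$, then $\mu_{s,\theta}$ is quasi-invariant. Conversely, if $\mu_{s,\theta}$ is quasi-invariant, then $\theta\in\cH^\alpha$ for every $\alpha<\frac1{3s}$.
\end{enumerate}
\end{theorem}

Every $\theta\in\cH^{2/3}$ therefore gives a quasi-invariant measure for all $s>1/2$. This includes the gaussian, so Theorem~\ref{known} is a special case. On the other hand, doubling the gaussian density on the unit disc (and normalizing) destroys quasi-invariance for every $s>2/3$. For $\psi=c\,\big||z|-1\big|^\lambda e^{-|z|^2}$ with $0<\lambda<1/6$, quasi-invariance holds for $s>2/(3+6\lambda)$ and fails for $1/2<s<2/(3+6\lambda)$.

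Part (2) leaves undecided the laws whose smoothness is exactly critical. We have not tried to optimize the moment assumption, and we prove nothing for $s\le1/2$, where the mass is infinite.

The closest results on general product measures concern translations. Shepp \cite{Sh} showed that a power of a law on $\R$ is quasi-invariant under all shifts in $\ell^2$ exactly when the law has a positive density with finite Fisher information, and shifts in $\ell^q$, $q<2$, are studied in \cite{AK}. Ramer's theorem on nonlinear maps \cite{Ra} was extended to differentiable measures in \cite{KP}. The laws in Theorem~\ref{main} may have infinite Fisher information, and the modified energies of \cite{PTV,K2}, which are corrections of the gaussian quadratic form, are not available for them. We estimate instead how far each Fourier coefficient moves.

To state this estimate we need some notation. Fix
\[
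\sigma\in(1/2,2/3],\qquad\sigma<s,\qquad p=\frac2{3\sigma}\in[1,4/3),
\]
and a small $\delta>0$. A \emph{polydisc} is a set $P=\{X:|X_n|<R_n\ \forall n\}$, where $R_n\ge1$, and $R_n=\la n^\delta$ for all but finitely many $n$. Its \emph{size} is $\|\la n^{-\sigma}R_n\|_{\ell^2}$. For $X\in\overline P$, write the solution with datum \eqref{data} as
\begin{equation}\label{defF}
u(t)=e^{-i\Theta}\sum_na_n\big(X_n+F_n(X)\big)e^{i(nx-n^2t)},\qquad\Theta=3\int_0^t\!\!\int_\T|u|^4.
\end{equation}
We extend $F$, like any function on $\overline P$, to $\C^\Z$ by $F(X)=F(\tilde X)$, where $\tilde X_n=X_n\min(1,R_n/|X_n|)$. We set $Y=X+F(X)$.

For $f:\C\to\C$ let $|f|_*=\sup|f|+\Lip f$. For a function $G$ of $X$, let $|G|_n$ be the norm $|\cdot|_*$ in the variable $X_n$, let $G^{[m]}=G-G|_{X_m=0}$, and define
\[
\cE_n(G)^2=|G|_n^2+\sum_{m\ne n}|G^{[m]}|_n^2+\mathbf 1_P\sum_m|\nabla_{X_m}G|^2 .
\]

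\begin{theorem}\label{smooth}
Let $\delta$ be small enough. For every $R$ there is $T\in(0,1]$ such that the following holds for every polydisc of size at most $R$ and all $|t|\le T$.
\begin{enumerate}
\item $F$ is $\frac12$-Lipschitz for the norm $\|\la n^{\delta-s}X_n\|_{\ell^2}$. Each $F_n$ is bounded and continuous on $\C^\Z$, and $\sup|F_n|\to0$ as $|n|\to\infty$.
\item For every even $q$ there is a nonnegative sequence $\rho\in\ell^p$ such that
\[
\|\cE_n(F_n)\|_{L^q}\lesssim\epsilon_n:=\la n^{-1}+\rho_n
\]
whenever the $X_m$ are independent, rotation invariant and bounded in $L^q$.
\end{enumerate}
\end{theorem}

The term $\la n^{-1}$ is a form of the gain of one derivative found in \cite{PTV}, and it leads to the index $1/2$. The term $\rho_n$ accounts for resonances between the frequency $n$ and three frequencies of size $|n|^{1/2}$. These move $X_n$ by about $|n|^{-3s/2}$ and lead to the index $1/(3s)$. The necessary conditions are proved by detecting these two effects with statistical tests.

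\subsection{Quasi-invariance up to blow-up in the focusing case}
For
\begin{equation}\label{foc}
(i\partial_t+\partial_x^2)u=-|u|^4u,
\end{equation}
a local in time result for gaussian data and even $s$ is proved in \cite{PTV}. Fix $0<s'<s-1/2$, and let $\mathcal O_t\subset H^{s'}$ be the set of data whose solution exists up to time $t$.

\begin{theorem}\label{focus}
Theorem~\ref{main} holds for \eqref{foc}, if quasi-invariance is understood as $\Phi(t)_\#(\mu_{s,\theta}|_{\mathcal O_t})\ll\mu_{s,\theta}$ for all $t$.
\end{theorem}

Section~\ref{S2} derives the sufficient conditions from Theorem~\ref{smooth}, which is proved in Section~\ref{S3}. Section~\ref{S4} contains the necessary conditions, and Section~\ref{S5} treats the focusing equation.

\section{Reduction to the smoothing estimate}\label{S2}

Suppose that the $X_m$ are independent. Let $\E_m$ denote integration in $X_m$ alone, and put $\cV(G)=\sum_m\|G-\E_mG\|_{L^2}^2$. Note that
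\[
\|G-\E_mG\|_{L^2}\le\min(\|G\|_{L^2},\|G^{[m]}\|_{L^2}),\qquad\cV(\E_jG)\le\cV(G).
\]
The first lemma is a variant of the Efron--Stein inequality \cite{ES}.

\begin{lemma}\label{ES}
If $B$ is finite and $j:B\to\Z$ takes each value at most $M$ times, then
\[
\Big\|\sum_{n\in B}(G_n-\E_{j(n)}G_n)\Big\|_{L^2}^2\le M\sum_{n\in B}\cV(G_n).
\]
\end{lemma}

\begin{proof}
The $\Pi_m=I-\E_m$ are commuting orthogonal projections. Hence
$|(\Pi_{j(n)}G_n,\Pi_{j(n')}G_{n'})|\le\frac12\|\Pi_{j(n')}G_n\|^2+\frac12\|\Pi_{j(n)}G_{n'}\|^2$. Sum over $n,n'$.
\end{proof}

If $f:\C\to\C$ is bounded and $\frac12$-Lipschitz, the formula
\[
U_f\psi(z)=\det(I+\nabla f(z))^{1/2}\,\psi(z+f(z))
\]
defines a unitary operator on $L^2(\R^2)$. For two such maps,
\begin{equation}\label{half}
\|U_f\psi-U_{f'}\psi\|_{L^2}\lesssim|f-f'|_*\|\psi\|_{H^1}.
\end{equation}
To see this, differentiate $U_{\lambda f+(1-\lambda)f'}\psi$ in $\lambda\in[0,1]$; all the maps involved are bi-Lipschitz, with Jacobian in $[1/4,9/4]$.

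\begin{proposition}\label{ac}
Let $\theta\in\cH^{p/2}$, and let $P,t$ be as in Theorem~\ref{smooth}. Then $Y_\#(\nu|_P)\ll\nu$.
\end{proposition}

\begin{proof}
\emph{Regularization.} Take $q=2$ in Theorem~\ref{smooth}; changing finitely many terms, we may assume $\epsilon_n\le1$. Convolve $\psi$ with a nonnegative radial $C_c^\infty$ mollifier at scale $\epsilon_n$, normalize in $L^2$, and call the result $\psi_n$. It is smooth, positive and radial, and $\sup_n\int|z|^2\psi_n^2<\infty$. Since $\sum_n\min(1,\epsilon_n\la\zeta)^2\lesssim\la\zeta^p$, Plancherel's theorem gives
\begin{equation}\label{sum}
\sum_n\big(\|\psi_n-\psi\|_{L^2}^2+\epsilon_n^2\|\psi_n\|_{H^1}^2\big)\lesssim\int\la\zeta^p|\widehat\psi(\zeta)|^2d\zeta<\infty.
\end{equation}
By Kakutani's theorem \cite{Ka}, $\nu$ is equivalent to $\nu'=\bigotimes\psi_n^2\,dz$. We work under $\nu'$.

\emph{The one-dimensional densities.} Regard $F_n$ as a function of $X_n$, and set
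\[
\omega_n=\frac{(U_{F_n}\psi_n)(X_n)}{\psi_n(X_n)}-1>-1 .
\]
Unitarity gives $\E_n\omega_n=-\frac12\E_n\omega_n^2$. By \eqref{half} and Theorem~\ref{smooth},
\[
\E\,\omega_n^2+\sum_{m\ne n}\E|\omega_n^{[m]}|^2\lesssim\epsilon_n^2\|\psi_n\|_{H^1}^2 .
\]
By \eqref{sum} and Lemma~\ref{ES}, the sums $\sum_{|n|\le M}\omega_n$ are bounded in $L^1$, and $\sum\omega_n^2<\infty$ a.s. Thus $\sum|\log(1+\omega_n)-\omega_n|<\infty$ a.s., and $\sum_{|n|\le M}\log(1+\omega_n)$ is bounded in probability.

\emph{Change of variables.} Let $Y^M$ have coordinates $Y_n$ for $|n|\le M$ and $X_n$ otherwise. When the latter coordinates are fixed, this is a bi-Lipschitz map of $\C^{2M+1}$ with derivative $I+D_M$, and $D_M$ has spectral radius at most $1/2$. Hence
\[
\nu'(O)=\int_{\{Y^M\in O\}}J_M\,d\nu',\qquad
J_M=\frac{\det(I+D_M)}{\prod_{|n|\le M}\det(I+\nabla_{X_n}F_n)}\prod_{|n|\le M}(1+\omega_n)^2 .
\]
A real matrix $D$ of spectral radius at most $1/2$ satisfies $|\log\det(I+D)-\operatorname{tr}D|\le\|D\|_{HS}^2$. As in Ramer's formula, the traces cancel. On $P$, the quotient in $J_M$ is therefore at least $\exp(-C\sum_n\cE_n(F_n)^2)$, which is positive a.s. It follows that for each $\varepsilon>0$ there is $C_\varepsilon$ such that
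\[
\nu'(P\cap\{Y^M\in O\})\le C_\varepsilon\nu'(O)+\varepsilon\qquad\text{for all }M,O.
\]
Since $Y^M\to Y$ in the product topology, Fatou's lemma gives the same bound for $Y$ when $O$ is open. Outer regularity concludes the proof.
\end{proof}

The phases in \eqref{defF} are harmless when $\theta$ is rotation invariant. Indeed $X\mapsto e^{i\vartheta}X$ preserves $\nu|_P$ and $\Theta$, and it multiplies $Y$ by $e^{i\vartheta}$. Averaging in $\vartheta$ shows that $e^{-i\Theta}Y$ and $Y$ have the same law under $\nu|_P$. The linear flow preserves $\nu$. Identifying $X$ with \eqref{data}, we get
\begin{equation}\label{gauge}
\Phi(t)_\#(\nu|_P)\ll\nu\iff Y_\#(\nu|_P)\ll\nu .
\end{equation}

\begin{proof}[Proof of the sufficient conditions in Theorem~\ref{main}]
Take $\sigma=2/3$ in case (1), and $\sigma$ close to $s$ in case (2), so that $\theta\in\cH^{p/2}$. Let $\mathcal B_R$ be the ball of radius $R$ in $H^{s-\sigma}$. By the Borel--Cantelli lemma, almost all of $\mathcal B_R$ is covered by countably many polydiscs of size at most $R+C$: take $R_n=\lfloor|X_n|\rfloor+1$ for finitely many $n$. By Proposition~\ref{ac} and \eqref{gauge}, there is $T=T(R)$ such that $\mathcal B_R\cap\Phi(t)^{-1}O$ is null whenever $O$ is null and $|t|\le T$.

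Now let $t$ be arbitrary. Iterating, we see that the data which stay in $\mathcal B_R$ up to time $t$ and then belong to $O$ form a null set. Let $R\to\infty$.
\end{proof}

\section{Proof of Theorem~\ref{smooth}}\label{S3}

We fix a small $\kappa>0$, and then $\delta$ so small that
\begin{equation}\label{param}
\gamma:=\sigma-\delta>1/2,\qquad\eta:=s-\sigma-\delta>0,\qquad5\delta\le\kappa\min(1,\eta).
\end{equation}
Put $u_n=a_nX_n$ and $v_n(t)=a_n(X_n+F_n)$. Then $v_n(0)=u_n$ and
\begin{equation}\label{eq}
i\dot v_n=\sum_{n_1-n_2+n_3-n_4+n_5=n}c\,e^{it\Omega}\,v_{n_1}\bar v_{n_2}v_{n_3}\bar v_{n_4}v_{n_5},
\end{equation}
where $\Omega=n^2+\sum_j(-1)^jn_j^2$ and $c=1-\#\{j\text{ odd}:n_j=n\}$.

We expand $v$ in a power series of the datum, as in \cite{Ch}, and estimate a majorant in Fourier--Lebesgue versions of Bourgain's spaces, as in \cite{GH}. The splitting into a random linear part and a smoother remainder goes back to \cite{B3}.

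\subsection{Norms on power series}
Let $G=\sum c_MM$ be a formal series, where $M$ runs over the monomials in the $u_m$ and $\bar u_m$. Let $\xi_m$ be independent and uniform on the unit circle. For $b=(b_m)\ge0$, and $q$ even or infinite, define
\[
\|G\|_{b,q}=\Big\|\sum|c_M|\,M(b\xi)\Big\|_{L^q}
\]
as a supremum over finite partial sums. Thus $\|G\|_{b,\infty}=\sum|c_M|M(b)$. These norms satisfy H\"older's inequality. Every monomial in independent rotation invariant variables has nonnegative expectation, so the norms increase with the $|c_M|$; this is the Hardy--Littlewood majorant property. For the same reason $\|G(u)\|_{L^q}\le\|G\|_{b,q}$ if the $u_m$ are independent, rotation invariant and bounded by $b_m$.

Given a polydisc, we write $\|G\|_q$ for the norm with $b_m=2a_mR_m$, and we regard $G$ as a function of $X$ through $u_m=a_m\tilde X_m$.

\begin{lemma}\label{norms}
If $\|G\|_\infty<\infty$ and the $X_m$ are independent and rotation invariant, then $\|\cE_n(G)\|_{L^q}\lesssim\|G\|_q$. Also $|G|_n\lesssim\|G\|_\infty$ everywhere.
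\end{lemma}

\begin{proof}
We first bound $(\sum_m|G^{[m]}|^2)^{1/2}$ and $(\sum_ma_m^2|\partial_{u_m}G|^2)^{1/2}$ in $L^q$; the derivatives in $\bar u_m$ are identical. Expanding the $q$-th powers, we may replace $c_M$ by $|c_M|$ and $u_m$ by $a_mR_m\xi_m$. Then $a_m|\partial_{u_m}G|\le|u_m\partial_{u_m}G|$. In each of the two sums of squares, the term $|c_Mc_{M'}|M\overline{M'}$ is counted at most $\deg M\deg M'\le2^{\deg M+\deg M'}$ times. Both norms are thus at most $\|G\|_q$.

Next write $G=\sum G_{jk}\tilde X_n^j\overline{\tilde X_n}{}^k$, with $G_{jk}$ free of $X_n$. Then $|G|_n\le\sum(1+j+k)R_n^{j+k}|G_{jk}|$, and likewise for $G^{[m]}$. Since $(2R_n)^{j+k}\|G_{jk}\|_q\le\|G\|_q$, we can sum over $j,k$.
\end{proof}

\subsection{A counting lemma}
Call a tuple $(n;n_1,\dots,n_5)$ in \eqref{eq} \emph{reduced} if $c\ne0$ and no frequency of odd index equals one of even index. Call $(n;n_1,n_2,n_3)$, with $n=n_1-n_2+n_3$, \emph{reduced} if $n\notin\{n_1,n_3\}$ or if its four entries are equal. A tuple with $c\ne0$ is either reduced, or becomes so when a suitable pair of equal frequencies with indices of opposite parity is deleted. Indeed, suppose that $n_4=n_5$ and $n=n_1$. Then $n_2=n_3$, and $c\ne0$ forces one of these two pairs to equal $n$; we delete the other. Deleting a pair does not change $\Omega$.

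The next lemma is the divisor argument of \cite{B1}, in a localized form used in \cite{DNY}.

\begin{lemma}\label{count}
Fix $\Omega$ and all but three of the entries of a reduced tuple. If two of the three free entries are $O(L)$, there are $O_\varepsilon(L^\varepsilon)$ possibilities.
\end{lemma}

\begin{proof}
The free entries $x,y,z$ lie in intervals of length $O(L)$. Up to order, they satisfy $x\pm y+z=A$ and $x^2\pm y^2+z^2=B$ for fixed $A,B$.

With the minus sign, $2(A-x)(A-z)=A^2-B$. If this vanishes, then $y=x$ or $y=z$. As the tuple is reduced, this common value is also that of a third entry, which is either fixed or equal to $A$. This leaves $O(1)$ possibilities. With the plus sign, $\zeta=x+e^{2\pi i/3}y+e^{4\pi i/3}z$ determines the triple and satisfies $2\zeta\bar\zeta=3B-A^2$.

In both cases it remains to count the divisors $\zeta$ of a fixed $D\ne0$, in $\Z$ or $\Z[e^{2\pi i/3}]$, which lie in a disc of radius $O(L)$ and satisfy $|\zeta|\ge|D|^{1/2}$. If there are three of them, their least common multiple gives
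$|D|\ge|\zeta_1\zeta_2\zeta_3|/\prod_{i<j}|\zeta_i-\zeta_j|\gtrsim|D|^{3/2}L^{-3}$.
Then $|D|\lesssim L^6$, and the divisor bound applies.
\end{proof}

\subsection{The majorant}
Put $r_0=2/\delta$ and $\beta=\delta^2/10$.

\begin{proposition}\label{core}
For every $R$ there is $T\in(0,1]$ such that the following holds if $\|\la n^\delta b_n\|_{\ell^2}\le R$ and $|t|\le T$.
\begin{enumerate}
\item On $\{|u_n|\le b_n\}$, $v_n(t)$ is given by a power series with $\|v_n(t)\|_{b,\infty}\lesssim R$. The map $u\mapsto v(t)-u$ is Lipschitz in $H^\delta$, with constant $C_R|t|^\beta\le1/2$.
\item If moreover $b_n\lesssim\la n^{-\sigma}$, then $v_n(t)-u_n$ is dominated coefficientwise by a series $w_n$ with nonnegative coefficients, independent of $t$, such that
\[
\|w_n\|_{b,\infty}\lesssim\la n^{-\gamma},\qquad\big(\la n^\gamma\|w_n\|_{b,q}\big)_n\in\ell^p\quad\text{for every even }q.
\]
\end{enumerate}
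\end{proposition}

\begin{proof}
\emph{Step 1: the spaces.} We expand $2\pi$-periodic functions of $t$ in the $e^{it\tau}$, $\tau\in\Z$. For $1\le r\le r_0$ and $0\le\lambda\le1$ set
\[
\|f\|_{\cX_r^\lambda}=\|\la n^\lambda\la\tau^{1-1/r+\beta}f(n,\tau)\|_{\ell^r(\Z^2)}\gtrsim\sum_\tau\|\la n^\lambda f(n,\tau)\|_{\ell^r_n}.
\]
Let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$. The Fourier matrix of $f\mapsto\chi(t/T)\int_0^tf$ is bounded by
\[
\cK(\tau',\tau)=CT\,\frac{\la{T(\tau'-\tau)}^{-4}+\la{T\tau'}^{-4}}{T^{-1}+|\tau|},
\]
and
\begin{equation}\label{duh}
\|\cK f\|_{\cX_r^\lambda}\lesssim T^\beta\|\la n^\lambda\la\tau^{-1/r+2\beta}f\|_{\ell^r}.
\end{equation}
Indeed, by Young's inequality the first part of $\cK$ costs the weight $(T^{-1}+|\tau|)^{-1/r+\beta}$. The second part has rank one in $\tau$. Its profile $T\la{T\tau'}^{-4}$ has norm $O(T^{-\beta})$, and H\"older's inequality in $\tau$ gains $T^{2\beta}$.

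Let $\cN(f_1,\dots,f_5)(n,\tau)=\sum|c|\prod f_j(n_j,\tau_j)$, where the sum is over the tuples of \eqref{eq} and $\tau=\Omega+\tau_1-\tau_2+\dots+\tau_5$. The frequencies $n_j$ which remain in the reduced tuple are called \emph{active}. Rank them by decreasing modulus, and let $L_1\ge L_2\ge\cdots$ be their dyadic sizes. Let $\cN_i$ be the part of $\cN$ where $n_i$ has rank $1$; there $|n|\le5|n_i|$.

\emph{Step 2: a tame estimate.} For $f_j\ge0$ we claim that
\begin{equation}\label{tame}
\|\cK\cN_i(f_1,\dots,f_5)\|_{\cX_r^\lambda}\lesssim T^\beta\|f_i\|_{\cX_r^\lambda}\prod_{j\ne i}\|f_j\|_{\cX_2^\delta}.
\end{equation}
We may take $\lambda=0$. By Minkowski's inequality we may fix the $\tau_j$; we also fix the ranks and $L_2=L$. Let $g_\Omega(n)$ be the sum at fixed $\Omega$, and let $\Pi=\|f_i\|_{\ell^r}\prod_{j\ne i}\|f_j\|_{\ell^2}$, the factor of rank $2$ being localized at size $L$. A deleted pair is summed by the Cauchy--Schwarz inequality.

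We apply Schur's test in $(n,n_i)$. If one of these two is fixed and five frequencies are active, split the other four factors into two groups of two and use the Cauchy--Schwarz inequality. By Lemma~\ref{count}, each value of a group occurs $O(L^\varepsilon)$ times. If three frequencies are active, the lemma applies directly. Hence $\|g_\Omega\|_{\ell^r}\lesssim L^\varepsilon\Pi$.

Young's inequality also gives $\sum_\Omega\|g_\Omega\|_{\ell^r}^r\le\|\sum_\Omega g_\Omega\|_{\ell^r}^r\lesssim(L^2\Pi)^r$. Use the first bound when $|\tau|\le L^{2r}$ and the second otherwise. The norm on the right of \eqref{duh} is then $O(L^{\varepsilon+4\beta r}\Pi)$. Since $4\beta r<\delta$, we can sum over $L$ and obtain \eqref{tame}.

With $(r,\lambda)=(2,\delta)$, this solves \eqref{eq} by contraction for $T=T(R)$, and gives the Lipschitz bound (take $T=|t|$). With $(r,\lambda)=(2,1)$ it shows that $H^1$ data give the usual $H^1$ solution. By continuity, the fixed point corresponds to the flow through \eqref{defF}.

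Let $Z(n,\tau)=u_n\mathbf 1_{\tau=0}$, and let $V=Z+W$ be the formal solution of $W=\cK\cN(V,\bar V,V,\bar V,V)$. Its coefficients are nonnegative and dominate those of the time Fourier coefficients of $v$. Put $w_n=\sum_\tau W(n,\tau)$, $W_q=\|W\|_{b,q}$ and $V_\infty=\|V\|_{b,\infty}$. By \eqref{tame} and induction on the degree, $\|V_\infty\|_{\cX_2^\delta}\le2R$. This proves (1).

Decreasing $T$, we may assume that
\begin{equation}\label{contr}
f\mapsto\sum_i\cK\cN_i(V_\infty,\dots,f,\dots,V_\infty)\qquad\text{($f$ in position $i$)}
\end{equation}
has norm at most $1/2$ on each of the finitely many spaces $\cX_r^\gamma$ used below. In case (2), $(\la n^\gamma b_n)\in\ell^{r_0}$, so $V_\infty\in\cX_{r_0}^\gamma$. In particular
\begin{equation}\label{point}
\sum_\tau\sup_n\la n^\gamma V_\infty(n,\tau)<\infty .
\end{equation}

\emph{Step 3: from $r_0$ to $p$.} Suppose that $W_q\in\cX_r^\gamma$ for all even $q$. Let $p\le r_1<r$ with $1/r_1-1/r\le\gamma-1/2$. We show that $W_q\in\cX_{r_1}^\gamma$; finitely many such steps prove (2).

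The terms in which the factor of rank $1$ is $W$ are absorbed by \eqref{contr}, by induction on the degree. In the other terms this factor is $Z$. Fix the $\tau_j$, the ranks and the $L_j$. The factor of rank $1$ and the weight $\la n^\gamma$ together give $L_1^{-\delta}$. The sum over $|\Omega|\lesssim L_1^2$ in \eqref{duh} costs $L_1^{4\beta}$. It is therefore enough to fix $\Omega$, drop the weight, normalize the factor of rank $1$ to modulus one, and bound the $\ell^{r_1}_n$ norm by $L_1^\varepsilon$. We omit the factors $L_1^\varepsilon$, and the norms which are summable in the $\tau_j$. There are four cases.

(a) \emph{Three frequencies are active.} By Lemma~\ref{count} there are $L_3$ reduced tuples. By \eqref{point} the $\ell^1$ norm is at most $L_3(L_2L_3)^{-\gamma}\le1$.

(b) \emph{Five are active, and a factor of rank $j\in\{2,3,4\}$ is $W$.} Bound the remaining factors by \eqref{point}. If $n$ or the frequency of rank $j$ is fixed, there are at most $L_3L_5\le(L_2L_3L_4L_5)^{1/2}$ tuples. Schur's test and H\"older's inequality give
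\[
(L_2L_3L_4L_5)^{1/2-\gamma}L_j^{1/r_1-1/r}\le1 .
\]

(c) \emph{Five are active, and only the factor of rank $5$ is $W$.} Fix its frequency, and let $m(n)$ be the number of tuples, so that $\sum_nm(n)\lesssim L_3L_4$. The tuples are reduced, so up to permutations they give distinct characters of $\xi$. For polynomials of bounded degree in $\xi,\bar\xi$, the $L^{2q}$ and $L^2$ norms are comparable \cite{Bon}. The sum of the products of the four factors $Z$ thus has $\|\cdot\|_{b,2q}$ norm $O(m(n)^{1/2}(L_2L_3L_4)^{-\sigma})$.

Put $h=\max(1/2,1/r_1)\le3\sigma/2$. As $m$ is integer valued, $\|m^{1/2}\|_{\ell^{r_1}}\lesssim(L_3L_4)^h$. Summing $W_{2q}$ over the last frequency, we get
\[
(L_2L_3L_4)^{2h/3-\sigma}L_5^{1-1/r-\gamma}\le L_5^{2h-3\sigma+1-1/r-\gamma}\le L_5^{3/2-3\sigma}\le1,
\]
because $2h\le1+1/r_1\le1/2+1/r+\gamma$.

(d) \emph{Five are active, and all factors are $Z$.} Again let $m(n)$ be the number of tuples. Now $\sum m(n)\lesssim\Pi:=L_3L_4L_5$. We claim that the support of $m$ has $O(L_2^{2+\varepsilon})$ elements. Let $k=O(L_2)$ be the signed sum of the four lower frequencies. If the index of rank $1$ is odd, then $2nk=\Omega+O(L_2^2)$. This leaves $O(L_2^2/|k|)$ values of $n$ for each $k\ne0$, while $k=0$ forces $|n|\lesssim L_2$ because $c\ne0$. If the index is even, then $(2n-k)^2=2\Omega+O(L_2^2)$, which leaves $O(L_2)$ values of $n$. This proves the claim.

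Hence $\|m^{1/2}\|_{\ell^p}\lesssim\min(\Pi^{1/p},L_2^{2/p-1}\Pi^{1/2})$. As in (c), and since $1/p=3\sigma/2$, the $\ell^p$ norm that we want is bounded by
\[
(L_2\Pi)^{-\sigma}\|m^{1/2}\|_{\ell^p}\lesssim\min\big((\Pi/L_2^2)^{\sigma/2},(L_2^2/\Pi)^{\sigma-1/2}\big)\le1 .\qedhere
\]
\end{proof}

We record a consequence of (2). Since $\gamma>1-1/p$, we have $\sum_n\|w_n\|_{b,q}<\infty$. With Khintchine's inequality, this shows that $\mathbf U(x)=\sum(u_n+w_n)e^{inx}$, evaluated at $u=b\xi$, has moments of all orders, uniformly in $x$. By Parseval's identity and $\ell^2\subset\ell^q$, the Fourier coefficients $C_k$ of any product of copies of $\mathbf U$ and $\overline{\mathbf U}$ satisfy
\begin{equation}\label{prod}
\sum_k\|C_k\|_{b,q}^q<\infty\qquad(q\text{ even}).
\end{equation}

\subsection{The leading term}\label{lead}
Let $P$ have size at most $R$. Put $b_n=4\la n^\eta a_nR_n$, so that $\|\la n^\delta b_n\|_{\ell^2}\le4R$ and $b_n\lesssim\la n^{-\sigma}$. Take $T$ from Proposition~\ref{core}, with $4R+4$ in place of $R$. A monomial with frequencies $m_1,\dots,m_d$ satisfies
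\begin{equation}\label{mult}
\|M\|_\infty=2^{-d}\prod_j\la{m_j}^{-\eta}\,M(b).
\end{equation}
If it occurs in $v_m$, then $|m|\le d\max|m_j|$.

Fix $n$ with $N=|n|$ large, and let $K=N^\kappa$. A variable $u_m$ or $\bar u_m$ is \emph{high} if $|m|>K$, and \emph{low} otherwise. Split $v_m=v_m^K+y_m+v_m''$ into the parts of degree $0$, $1$ and at least $2$ in the high variables. By \eqref{mult} and Proposition~\ref{core},
\begin{equation}\label{split}
\|v_m^K\|_\infty\lesssim2^{-|m|/K},\qquad\|y_m\|_\infty\lesssim\la m^{2\delta}a_m,\qquad
a_n^{-1}\|v_n''\|_q\lesssim N^{2\delta}K^{-\eta}\,N^\gamma\|w_n\|_{b,q}.
\end{equation}
By \eqref{param}, the last quantity is in $\ell^p$ for even $q$, and tends to $0$ for $q=\infty$.

Let $U=\sum v_m^Ke^{i(mx-m^2t)}$, and let $A_k(t)$ and $A_k'(t)$ be the Fourier coefficients of $3|U|^4$ and $2|U|^2U^2$. Below, $C$ in an exponent is an absolute constant.

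\begin{lemma}\label{WKB}
We have $\|a_n^{-1}(y_n(t)-u_n)-H_n\|_\infty\lesssim K^CN^{-2}$, where
\[
H_n=\sum_{0<|k|\le K^2}\frac{A_k(0)-A_k(t)e^{it(2nk-k^2)}}{2nk}\,\tilde X_{n-k}.
\]
\end{lemma}

\begin{proof}
All bounds are in $\|\cdot\|_\infty$. Since $v^K$ solves \eqref{eq}, the series $A_k$, $A_k'$ and their first two time derivatives are $O(K^C2^{-|k|/(2K)})$. For $|m-n|\le3K^2$, the part of \eqref{eq} of degree one reads
\begin{equation}\label{lin}
i\dot y_m=\sum_{0<|k|\le K^2}A_ke^{it(m^2-(m-k)^2)}y_{m-k}+\sum_{|k|\le K^2}A_k'e^{it(m^2+(m-k)^2)}\bar y_{k-m}+O(N^{-\infty}).
\end{equation}
The error contains the terms with $|k|>K^2$ and a multiple of $v_m^K$ coming from $\Theta$. The same equation holds near $-n$. Thus $y_m$ and $\dot y_m$ are $O(K^Ca_n)$ for all these $m$.

One integration by parts shows that $y_m(t)-u_m=O(K^Ca_n/N)$ for $|m-n|\le K^2$, and that the second sum in \eqref{lin} contributes $O(K^Ca_n/N^2)$. Keeping the boundary terms of the first sum, we get
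\[
y_n(t)-u_n=a_nH_n+\sum_{0<|k|\le K^2}\int_0^t\frac{e^{it'(2nk-k^2)}}{2nk}\big(\dot A_ky_{n-k}+A_k\dot y_{n-k}\big)dt'+O(K^Ca_n/N^2).
\]
Insert \eqref{lin} for $\dot y_{n-k}$. The terms without oscillating factor add up to
\[
-iy_n\sum_{0<|k|\le K^2}\frac{A_kA_{-k}}{2nk}=0 .
\]
All other terms oscillate with frequency $\gtrsim N$, and a second integration by parts concludes the proof.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{smooth}]
Take $\kappa$ so small that $K^C\le N^{1/2}$, and set $H_n=0$ for the finitely many small $n$. By \eqref{split} and Lemma~\ref{WKB},
\begin{equation}\label{rem}
\rho_n:=\sup_{|t|\le T}\|F_n-H_n\|_q\quad\text{belongs to }\ell^p,
\end{equation}
and $\|F_n\|_\infty\to0$. The rest of (1) follows from Proposition~\ref{core}, since $X_n\mapsto\tilde X_n$ is $1$-Lipschitz.

By \eqref{prod} and H\"older's inequality, $\sum_{k\ne0}\|A_k\|_q/|k|\lesssim1$ uniformly in $K$ and $t$. The series $A_k$ involves only low variables, and $\cE_n(A_k\tilde X_{n-k})\lesssim\cE_n(A_k)(1+|X_{n-k}|)$. The bound for $\cE_n(A_k)$ in the proof of Lemma~\ref{norms} is a function of the low variables, hence independent of $X_{n-k}$. Therefore $\|\cE_n(H_n)\|_{L^q}\lesssim\la n^{-1}$. Lemma~\ref{norms} applied to $F_n-H_n$ completes the proof of (2).
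\end{proof}

\section{Proof of the necessary conditions in Theorem~\ref{main}}\label{S4}

Assume that $\mu_{s,\theta}$ is quasi-invariant. All expectations are now under $\nu$. Once the parameters are chosen, we fix a polydisc with $\nu(P\cap\{X_0X_1\ne0\})>0$ and a time $0<t\le T$.

\subsection{Invariance under rotations}
Suppose that $\theta$ is not rotation invariant. Then there are $\ell\ne0$ and $\phi\in C_c(\C)$ with $\phi(e^{i\vartheta}z)=e^{i\ell\vartheta}\phi(z)$ and $\int\phi\,d\theta\ne0$. Take $t/\pi$ irrational. By Weyl's equidistribution theorem and the law of large numbers,
\[
\Big|\frac1N\sum_{n=1}^Ne^{i\ell n^2t}\phi(X_n)\Big|\to0\quad\text{a.s.}
\]
Replace $X_n$ by its value $e^{-i\Theta-in^2t}(X_n+F_n)$ at time $t$. Since $F_n\to0$, the limit becomes $|\int\phi\,d\theta|$ a.s.\ on $P$. This contradicts quasi-invariance.

So $\theta$ is rotation invariant, and \eqref{gauge} shows that for any functions $S_j$,
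\begin{equation}\label{cont}
S_j(X)\to0\text{ in probability}\ \Longrightarrow\ \mathbf 1_PS_j(Y)\to0\text{ in probability}.
\end{equation}

\subsection{Test functions}
Let $\varphi_r$ be the gaussian density on $\R^2$ with covariance $r^2I$, and set
\[
f_r=\theta*\varphi_r,\qquad d(r)=r^2\int\frac{|\nabla f_r|^2}{f_r}.
\]
Fisher information decreases under convolution. Hence $d(r)\le2$, the function $d(r)/r^2$ is nonincreasing, and $d(r)\gtrsim r^2$ for $r\le1$.

\begin{lemma}\label{fisher}
For $j\ge1$ and $q\ge2$,
\begin{equation}\label{fi}
\int|r^j\nabla^jf_r|^qf_r^{1-q}\lesssim d(r/2),\qquad\sup_{r\le r'\le4r}\|\sqrt{f_{r'}}-\sqrt{f_r}\|_{L^2}^2\lesssim d(r/2).
\end{equation}
If $0<\alpha<1$ and $\sum_{j\ge0}4^{\alpha j}d(2^{-j})<\infty$, then $d\theta=\psi^2dz$ with $0\le\psi\in H^\alpha$.
\end{lemma}

\begin{proof}
Write $f_r=\phi^2*\varphi$, where $\phi^2=f_{r/2}$ and $\varphi=\varphi_{\sqrt3r/2}$. We have $r^j\nabla^j\varphi=h\varphi$, where $h$ is a fixed polynomial in $y/r$ and $\int h\varphi=0$. Thus, with $\phi_1=\phi(x-y)$ and $\phi_2=\phi(x-y')$,
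\[
r^j\nabla^jf_r(x)=\iint h(y)(\phi_1^2-\phi_2^2)\varphi(y)\varphi(y')\,dy\,dy'.
\]
Since $|\phi_1^2-\phi_2^2|\le|\phi_1-\phi_2|^{2/q}(\phi_1+\phi_2)^{2-2/q}$, H\"older's inequality gives
\[
|r^j\nabla^jf_r|^qf_r^{1-q}\lesssim\iint|h(y)|^q|\phi_1-\phi_2|^2\varphi(y)\varphi(y')\,dy\,dy'.
\]
The integral in $x$ is $O(r^2\|\nabla\phi\|_{L^2}^2)=O(d(r/2))$. The second bound in \eqref{fi} follows from the first, because $r\partial_rf_r=r^2\Delta f_r$.

Finally, $\phi_j=\sqrt{f_{2^{-j}}}-\sqrt{f_{2^{1-j}}}$ satisfies $\|\phi_j\|_{L^2}^2+4^{-j}\|\nabla\phi_j\|_{L^2}^2\lesssim d(2^{-j-1})$. By real interpolation between $L^2$ and $H^1$, the sequence $\sqrt{f_{2^{-j}}}$ converges in $H^\alpha$. The square of its limit is the density of $\theta$.
\end{proof}

\begin{lemma}\label{test}
Let $0<r\le1$. There are a smooth bounded $g:\C\to\C$ and a number $d'(r)\ge0$ such that
\[
\int g\,d\theta=0,\qquad\int\nabla g\,d\theta=-\frac{d'(r)}{2r}I,\qquad d(r)-\tfrac14d(r/2)\le d'(r)\le d(r).
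\]
Moreover, let $f$ be bounded and $\frac12$-Lipschitz, and put $\tau(z)=z+f(z)$ and $\Lambda=1+|f|_*/r$. Then for $j=1,2$ and every bounded Lipschitz $\phi$,
\begin{equation}\label{tb}
\int\big(|g|^2+r^2|\nabla g|^2\big)\circ\tau\,d\theta\lesssim\Lambda^2d(r/2),\qquad
\Big|\int(r^j\nabla^jg\circ\tau)\,\phi\,d\theta\Big|\lesssim\Lambda^2d(r/2)|\phi|_* .
\end{equation}
\end{lemma}

\begin{proof}
Let $g_0$ equal $r\nabla f_r/f_r$ where this vector has length at most $C_0$, and $0$ elsewhere. Put $g=g_0*\varphi_r$ and $d'(r)=\int|g_0|^2f_r$. The two identities follow from rotation invariance. By \eqref{fi} with $q=4$, we have $0\le d(r)-d'(r)\lesssim C_0^{-2}d(r/2)$, and we fix $C_0$ large.

Write $d=d(r/2)$. We have $\|(g_0\circ\tau)U_f\sqrt{f_r}\|_{L^2}^2=d'(r)\le4d$. By \eqref{half} and \eqref{fi}, $\|U_f\sqrt{f_r}-\sqrt{f_{4r}}\|_{L^2}^2\lesssim\Lambda^2d$. As $g_0$ is bounded,
\begin{equation}\label{g0}
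\int|g_0\circ\tau|^2f_{4r}\lesssim\Lambda^2d .
\end{equation}
Now
\[
\nabla^jg(\tau(z))=\int g_0(\tau(x))\,\nabla^j\varphi_r(\tau(z)-\tau(x))\det\nabla\tau(x)\,dx .
\]
On the segment from $z-x$ to $\tau(z)-\tau(x)$, the modulus is at least $|z-x|/2$. So the kernel is $O(r^{-j}\varphi_{4r}(z-x))$, and the first bound in \eqref{tb} follows from \eqref{g0} and the Cauchy--Schwarz inequality.

For the second bound, replace $r^j\nabla^j\varphi_r(\tau(z)-\tau(x))\phi(z)$ by $r^j\nabla^j\varphi_r(z-x)\phi(x)$. The error is $O(r\Lambda|\phi|_*\varphi_{4r}(z-x))$. After integration in $z$, we are left with
\[
|\phi|_*\int|g_0\circ\tau|\big(|r^j\nabla^jf_r|+r\Lambda f_{4r}\big)\lesssim\Lambda^2d\,|\phi|_*,
\]
where we used \eqref{fi}, \eqref{g0}, $f_r\lesssim f_{4r}$ and $r\lesssim\sqrt d$.
\end{proof}

From now on $\epsilon_n$ is given by Theorem~\ref{smooth} with $q=8$. Let $B\subset\Z$ be finite, and choose $r_n\in[\epsilon_n,1]$ for $n\in B$. Let $g_n$ be the function of Lemma~\ref{test} at scale $r_n$, and put
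\[
d_n=d(r_n/2),\qquad D=\sum_{n\in B}d_n,\qquad\cL_nG=\E_n\big[\nabla g_n(X_n)\,G\big].
\]
The operator $\cL_n$ is real linear. On functions free of $X_n$, it is multiplication by $-d'(r_n)/(2r_n)$. By \eqref{tb},
\begin{equation}\label{Lb}
|\cL_nG|\lesssim d_nr_n^{-1}|G|_n,\qquad\|g_n(Y_n)\|_{L^2}^2\lesssim d_n .
\end{equation}

\begin{proposition}\label{stat}
Let $Q_n$ be free of $X_n$, with $\|(|Q_n|^2+\sum_m|Q_n^{[m]}|^2)^{1/2}\|_{L^4}\le\Gamma$. Then
\begin{gather*}
\Big\|\sum_{n\in B}\bar Q_ng_n(X_n)\Big\|_{L^1}\lesssim\Gamma D^{1/2},\\
\Big\|\sum_{n\in B}\bar Q_n\big(g_n(Y_n)-\cL_nF_n\big)\Big\|_{L^1}\lesssim\Gamma D^{1/2}+\Gamma\sum_{n\in B}d_n\frac{\epsilon_n^2}{r_n^2}.
\end{gather*}
\end{proposition}

\begin{proof}
Put $\Lambda=1+\cE_n(F_n)/r_n$, which is bounded in $L^8$. Apply \eqref{tb} to the maps $F_n-\lambda F_n^{[m]}$, $0\le\lambda\le1$, which are $\frac12$-Lipschitz in $X_n$. This gives
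\[
\E_n|g_n(Y_n)|^2+\sum_{m\ne n}\E_n|g_n(Y_n)^{[m]}|^2\lesssim\Lambda^4d_n .
\]
Hence $\cV(\bar Q_ng_n(Y_n))\lesssim\Gamma^2d_n$. By Lemma~\ref{ES} we may replace $g_n(Y_n)$ by $\E_ng_n(Y_n)$, at the cost $\Gamma D^{1/2}$. Taylor's formula and \eqref{tb} with $j=2$ give
$|\E_ng_n(Y_n)-\cL_nF_n|\lesssim\Lambda^2d_n|F_n|_n^2/r_n^2$. This proves the second estimate. The first is the same argument with $F=0$.
\end{proof}

\subsection{Smoothness of the density for $s>2/3$}
Take $\sigma=2/3$, so that $\rho\in\ell^1$. By Lemma~\ref{fisher}, it is enough to show that $\Sigma_J=\sum_{j=0}^J2^jd(2^{-j})$ is bounded. Suppose not. Since $\Sigma_J\le2^{J+2}$, we have $\Sigma_{J+1}\le3\Sigma_J$ for infinitely many $J$. We let $J\to\infty$ along these values. Then
\[
\Sigma_J':=\sum_{j=0}^J2^jd'(2^{-j})\in[\Sigma_J/2,\Sigma_J].
\]
Let $\lambda_N=(\sum_{n\ge N}\rho_n)^{1/2}$ and $B_N=\{N\le n<2N:\rho_n\le\lambda_N/N\}$. Then $\lambda_N\to0$ and $|B_N|\ge(1-\lambda_N)N$. Fix a large integer $L$. Let $B$ be the union of the $B_N$ for $N=2^jL$, $0\le j\le J$, and put $r_n=2^{-j}$ on $B_N$. Thus $\epsilon_n/r_n\le2/L$ and $D\lesssim L\Sigma_J$. Consider
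\[
S(X)=\sum_{n\in B}\bar X_{n-1}\,g_n(X_n).
\]
By Proposition~\ref{stat}, $S(X)/\Sigma_J\to0$ in $L^1$.

We compute $S(Y)$, all errors being in $L^1$. By \eqref{Lb}, replacing $\bar Y_{n-1}$ by $\bar X_{n-1}$ costs $\sum\epsilon_{n-1}d_n^{1/2}\lesssim D^{1/2}$. By Proposition~\ref{stat}, replacing $g_n(Y_n)$ by $\cL_nF_n$ costs $D^{1/2}+\Sigma_J/L$. By \eqref{rem} and \eqref{Lb}, replacing $F_n$ by $H_n$ costs $o(\Sigma_J)$. Finally, Lemma~\ref{ES} allows us to apply $\E_{n-1}$ to the $n$-th term, at the cost $(\sum d_n^2)^{1/2}\lesssim D^{1/2}$. Only the term $k=1$ of $H_n$ survives, and
\[
S(Y)=-\sum_{n\in B}\frac{d'(r_n)}{4nr_n}\,\E[\bar X_{n-1}\tilde X_{n-1}]\,\big(A_1(0)-A_1(t)e^{it(2n-1)}\big)+O(\Sigma_J/L)+o(\Sigma_J).
\]
Here $A_1$ depends on $n$ through $K=n^\kappa$. By \eqref{prod} and \eqref{mult}, it converges in $L^2$ to a limit $\mathcal A(t)$. Also $\sum_{B_N}1/n\to\log2$ and $\sum_{B_N}e^{2int}/n\to0$. Therefore
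\[
\frac{S(Y)}{\Sigma_J}=-\frac{\log2}4\,\E|X_0|^2\,\frac{\Sigma_J'}{\Sigma_J}\,\mathcal A(0)+O(1/L)+o(1),
\]
with a constant in $O(1/L)$ independent of $L$. By \eqref{cont} and Fatou's lemma, $\|\mathbf 1_P\mathcal A(0)\|_{L^1}\lesssim1/L$. Hence $\mathcal A(0)=0$ a.s.\ on $P$.

However, $\mathcal A(0)=3\int_\T|u(0)|^4e^{-ix}$ has nonnegative coefficients, and it contains the monomial $u_1\bar u_0|u_0|^2$. So $\E[\mathbf 1_P\bar X_1X_0\mathcal A(0)]>0$, a contradiction.

\subsection{Smoothness of the density for $s\le2/3$}
Take $\sigma=s-\kappa$, with $\kappa$ small. We first exhibit a resonant term of $F_n$. Let $N$ be large, $K=N^\kappa$ and $k=\lfloor K^{C_1}\rfloor$, where $C_1$ is a large absolute constant. High and low variables, and $v^K$, are defined with this $K$. For $n=jl$, with integers $j,l\in[\sqrt N,2\sqrt N]$, set
\[
n_1=n-k,\qquad n_2=kj-k,\qquad n_3=kj+l-k,\qquad n_4=l-k .
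\]
Then $n_1-n_2+n_3-n_4=n$ and $n_1^2-n_2^2+n_3^2-n_4^2=n^2$. Put
\[
Q_n(X)=X_{n_1}\bar X_{n_2}X_{n_3}\bar X_{n_4},\qquad
\varrho_n=\frac{a_{n_1}a_{n_2}a_{n_3}a_{n_4}}{a_n}\asymp k^{-2s}N^{-3s/2},\qquad
\Xi_N=-12i\int_0^tv_0^K\,dt'.
\]

\begin{lemma}\label{res}
The terms of the series $F_n$ which are divisible by $Q_n$ add up to $\varrho_nQ_n(\Xi_N+o(1))$. Those which are divisible by $\bar Q_n$ and involve $X_n$ add up to $\varrho_n\bar Q_n\,o(1)$. Here $o(1)$ is in the norm $\|\cdot\|_\infty$, uniformly in $j,l$, as $N\to\infty$.
\end{lemma}

\begin{proof}
Let $\mathbf Q=u_{n_1}\bar u_{n_2}u_{n_3}\bar u_{n_4}$, and let $M\ne1$ divide $\mathbf Q$ or $\overline{\mathbf Q}$. Apply Proposition~\ref{core}(1) with each $b_{n_i}$ increased by $\la{n_i}^{-\delta}$. It shows that the terms of $v_m$ divisible by $M$ add up to $MG$, with $\|G\|_{b,\infty}\lesssim N^{4\delta}$. By \eqref{mult}, the part of $G$ involving a high variable is $O(N^{4\delta}K^{-\eta})=o(1)$. This proves the second assertion.

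Let $y_m^M$ be the remaining part of $G$. Let $m_M$ and $\omega_M$ be the signed sums of the frequencies of $M$ and of their squares. By \eqref{mult}, $\|y_m^M\|_\infty\lesssim K2^{-|m-m_M|/K}$. Inspection of the four frequencies gives
\begin{equation}\label{nonres}
|m_M|\ge k,\qquad\text{and}\qquad|m_M^2-\omega_M|\gtrsim\sqrt N\,|m_M|\quad\text{if }\deg M\in\{2,3\}.
\end{equation}
Indeed, if $M$ has degree $2$ or $3$ and involves $n_1$, then $|m_M|=n_1+m'$ with $\sqrt N\lesssim|m'|\lesssim k\sqrt N$, and the difference is $2n_1m'+O(k^2N)$ or $\asymp N^2$. For two of the frequencies $n_2,n_3,n_4$, it is $\gtrsim|m_M|\min_in_i$ in modulus. For all three, $|m_M|=k$ and its modulus is $\asymp kN$.

Take the coefficient of $M$ in \eqref{eq}, for $|m-m_M|\le K^2$. Up to $O(N^{-\infty})$, $i\dot y_m^M$ is a sum of $O(K^C)$ terms. Each is $c\,e^{it\Omega}$ times a product of five factors, which up to conjugation are $v_{m'}^K$ with $|m'|\le K^2$, or $y_{m'}^{M'}$ with $|m'-m_{M'}|\le K^2$. In particular all these factors have time derivatives $O(K^C)$, with $C$ independent of $C_1$. A term with $|\Omega|\gtrsim k$ therefore has time integral $O(K^C/k)$.

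This applies to every term with a single factor $y$. Indeed $\Omega=m^2\pm m'^2+O(K^4)$, with $|m|,|m'|\gtrsim k$; for the minus sign, $m$ and $m'$ have the same sign, and $c=0$ if they are equal. Hence, if $\deg M=1$, then $y_m^M(t)=y_m^M(0)+O(K^C/k)$. The initial value is $1$ if $M=u_m$ and $0$ otherwise.

We now show by induction that $y_m^M=O(K^C/k)$ when $\deg M$ is $2$ or $3$. Up to errors of this size, the only terms with several factors $y$ are those in which each such factor is $y_{n_i}^{u_{n_i}}=1+O(K^C/k)$ or its conjugate. For them $\Omega=m^2-\omega_M+O(K^4)$, so $|\Omega|\gtrsim k$ by \eqref{nonres}.

For $M=\mathbf Q$ and $m=n$, the same reduction leaves $3!\,2!=12$ terms. Each has $\Omega=0$, $c=1$ and fifth factor $v_0^K$. Thus $y_n^{\mathbf Q}=\Xi_N+O(K^C/k)$, and we choose $C_1>C$.
\end{proof}

By Lemma~\ref{fisher}, it is enough to show that for each $\alpha<1/(3s)$ we have $d(r)<r^{2\alpha}$ for all small $r$. Suppose that $d(r)\ge r^{2\alpha}$ along a sequence $r\to0$. Halve $r$ as long as $d(r/2)>2d(r)$; this stops because $d\le2$. So we may also assume $d(r/2)\le2d(r)$, and then $d'(r)\asymp d(r/2)\asymp d(r)$.

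Define $N$ by $r=K^{C_2}N^{-3s/2}$, where $C_2$ is an absolute constant chosen below; the exponents $C$ may depend on $C_1$ but not on $C_2$. Let $B$ be the set of the $n=jl$ as above with $\rho_n\le KN^{-1/p}$, and fix one factorization of each. By the divisor bound there are $N^{1-o(1)}$ products, and the condition on $\rho_n$ removes $O(N/K)$ of them. Thus $|B|\ge N/K$. Taking $r_n=r$, we have
\[
\epsilon_n\lesssim K^3N^{-3s/2}\quad(n\in B),\qquad D\gtrsim K^{-1}N^{1-3s\alpha}.
\]
Each map $n\mapsto n_i$ takes any given value $O(\sqrt N)$ times. Put
\[
S(X)=\sum_{n\in B}\overline{Q_n(X)}\,g_n(X_n),\qquad\Delta=\frac{d'(r)}{2r}\sum_{n\in B}\varrho_n\gtrsim K^{-C-C_2}D .
\]
Choose $C_2$ large, and then $\kappa$ small. Then
\begin{equation}\label{err}
K^C\big(D^{1/2}+K^{-2C_2}D+N^{3/4}d(r)\big)=o(\Delta).
\end{equation}
In particular $S(X)/\Delta\to0$, by Proposition~\ref{stat}.

On $P$ we have $Q_n(Y)=Q_n(\tilde X+F)$, and the four factors of the right-hand side are $O(K)$ everywhere. Let $Q_n'$ be its value at $X_n=0$. We modify $S(Y)$ in four steps, each with an error in $L^1$ bounded by \eqref{err}.
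\begin{itemize}
\item Replace $Q_n(\tilde X+F)$ by $Q_n'$. The difference is $O(K^3\sum_i|F_{n_i}^{[n]}|)$, and $\sum_{m\ne n}\|F_m^{[n]}\|_{L^2}^2\lesssim\sum_m\epsilon_m^2<\infty$, where the first sum is over both indices. By \eqref{Lb} the cost is $K^CD^{1/2}$.
\item Replace $g_n(Y_n)$ by $\cL_nF_n$. Theorem~\ref{smooth} remains valid with $X_n=0$, so Proposition~\ref{stat} applies to $Q_n'$ with $\Gamma=K^C$.
\item Replace $Q_n'$ by $Q_n(\tilde X)$. Since $\|\cL_nF_n\|_{L^2}\lesssim d(r)$, the cost is $K^Cd(r)\sum_{n,i}\epsilon_{n_i}\lesssim K^Cd(r)N^{3/4}$, by the Cauchy--Schwarz inequality.
\item Apply $\E_{n_1}\cdots\E_{n_4}$ to the $n$-th term. By \eqref{Lb}, $\cV(\overline{Q_n(\tilde X)}\cL_nF_n)\lesssim K^Cd(r)^2$. Four applications of Lemma~\ref{ES} cost $K^Cd(r)N^{3/4}$.
\end{itemize}
After the last step, the only terms of $F_n$ that contribute are divisible by $Q_n$ or by $\bar Q_n$. The latter must involve $X_n$, because otherwise $\cL_n$ acts on them as a real scalar. Lemma~\ref{res} and \eqref{Lb} now give
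\[
S(Y)/\Delta=-(\E|X_0|^2)^4\,\Xi_N+o(1)\quad\text{in }L^1(P).
\]
By Proposition~\ref{core}(1), $|\Xi_N+12itX_0|\lesssim t^{1+\beta}$ on $P$, uniformly in $N$. If $t$ is small, $\mathbf 1_P\Xi_N$ does not tend to $0$ in probability. This contradicts \eqref{cont}.

\subsection{Positivity of the density}
We know now that $d\theta=\psi^2dz$ with $\psi$ radial. Suppose that the set $\mathcal Z\subset(0,\infty)$ of radii where $\psi$ vanishes has positive measure. Since $(0,\infty)$ is connected, there is $r_*>0$ each of whose neighbourhoods meets both $\mathcal Z$ and its complement in positive measure. We may assume that the complement has positive measure in every left neighbourhood of $r_*$; the other case is symmetric. Choose a polydisc with $R_m>r_*+1$ for all $m$, and the corresponding $T$.

Fix $m$. The function $t\mapsto|Y_m(t)|$ is absolutely continuous, because $|u|^4u\in L^1_{t,x}$. By quasi-invariance and Fubini's theorem, for a.e.\ $X\in P$ it avoids $\mathcal Z$ at almost every time. Its range on $[-T,T]$ is then an interval which meets $\mathcal Z$ in a null set, so $r_*$ is not interior to it. Hence, almost surely, $|X_m|<r_*$ implies $|Y_m(t)|\le r_*$ for all $|t|\le T$.

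By continuity of $F_m$, we get $|Y_m(t)|\le r_*$ at every point of the torus $X=r_*\xi$. This holds for every $m$, so conservation of mass forces equality. In particular $|v_0(t)|^2$ is constant in time on this torus.

Coefficientwise, $\frac d{dt}|v_0|^2=2\operatorname{Im}\big(\overline{\int_\T u}\cdot\int_\T|u|^4u\big)$. Take the Fourier coefficient in $\xi$ at the character $\bar\xi_0\xi_1\xi_2\xi_6\bar\xi_4\bar\xi_5$. By \eqref{prod}, the right-hand side gives a series of continuous functions of $t$ which converges normally. Its sum is therefore continuous, and so vanishes identically. But at $t=0$ only the monomial $\bar u_0u_1u_2u_6\bar u_4\bar u_5$ contributes, and its coefficient is not zero. This contradiction shows that $\psi>0$ a.e., and completes the proof of Theorem~\ref{main}. \qed

\section{Proof of Theorem~\ref{focus}}\label{S5}

The local theory of \cite{B1} does not depend on the sign of the nonlinearity. For \eqref{foc}, the quantities $\Theta$, $c$, $A_k$, $A_k'$ and $\Xi_N$ change sign, and all estimates are unchanged. Section~\ref{S4} uses only data in a polydisc and times $|t|\le T$, for which the solutions exist. It therefore gives the necessary conditions.

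The argument at the end of Section~\ref{S2} shows that, for a null set $O$, the data whose solution stays bounded in $H^{s-\sigma}$ up to time $t$ and then belongs to $O$ form a null set. By persistence of regularity, the solution of almost every datum in $\mathcal O_t$ is bounded in $H^{s-\sigma}$ up to time $t$. This gives the sufficient conditions. \qed

The same reasoning applies to \eqref{NLS}. Thus \cite{XYZ} enters Theorem~\ref{main} only to ensure that the solutions exist for all times.

\end{document}
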